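\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bN}{\mathbb N}
\newcommand{\bT}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\hK}{\widehat{\mathcal K}}
\newcommand{\Sc}{\mathbb S^{S^1}}
\newcommand{\phat}{^{\wedge}_{p}}
\newcommand{\rel}{\mathrm{rel}}
\DeclareMathOperator{\holim}{holim}
\DeclareMathOperator{\colim}{colim}
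\DeclareMathOperator{\hoeq}{hoeq}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nrd}{Nrd}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\begin{document}

\title[Failure of chromatic convergence for $K$-theory]
{The failure of Waldhausen's chromatic convergence for $K(L_n\bS)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$, the map $K(\bS_{(p)})\to\holim K(L_n\bS)$ has
infinite cokernel on $\pi_{2p-2}$, and so is not a weak equivalence.
\end{abstract}

\maketitle

\section{Introduction}

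The Chromatic Convergence Theorem of Hopkins and Ravenel rebuilds the
$p$-local sphere from its localizations $L_n\bS$, and
Waldhausen~\cite{Wal} conjectured that the algebraic $K$-theory of the
sphere can be rebuilt in the same way. Because the telescope conjecture
is false~\cite{BHLS}, his conjecture now has two forms, one for the
finite localizations $L_n^f$ and one for the localizations $L_n$
\cite[1.8, 1.11]{BMY2}. The second, stated for the $p$-complete sphere,
is the form used in the program of Rognes (see~\cite[\S1]{BMY1}).

Several partial results support the conjecture. McClure and
Staffeldt~\cite{MS} proved it with $L_n\bS$ replaced by its connective
cover. Blumberg, Mandell, and Yuan~\cite[1.1]{BMY1} proved the analogue
for topological cyclic homology,
\begin{equation}\label{eq:BMY}
TC(\bS\phat)\phat\simeq\holim_n TC(L_n(\bS\phat))\phat,
\end{equation}
and later showed that $K(\bS_{(p)})$ is $p$-locally a summand of the
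limit for $L_n^f$ \cite[1.9]{BMY2}. Recently Ko~\cite{Ko} identified
both limits with $K$-theory spectra of limit categories. He leaves both
forms of the conjecture open, but predicts from an arithmetic analogy
that the comparison maps are split injective with nonzero cofiber
\cite[1.2]{Ko}. In this paper we disprove the $L_n$ form of the
conjecture at every prime.

\begin{thm}\label{main}
Let $S=\bS_{(p)}$ or $\bS\phat$. The cokernel of
\[
\pi_{2p-2}K(S)\longrightarrow\pi_{2p-2}\holim_n K(L_nS)
\]
contains an infinite dimensional $\bF_p$-vector space. The same holds
with $K$ replaced by its $p$-completion.
\end{thm}

The trace $K(\bS\phat)\phat\to TC(\bS\phat)\phat$ is a connective cover
(see~\cite[\S1]{BMY1}). Combining this with~\eqref{eq:BMY} gives the
following comparison of the two limits.

\begin{cor}
On connective covers, the cyclotomic trace
\[
\holim_n K(L_n(\bS\phat))\phat\longrightarrow
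\holim_n TC(L_n(\bS\phat))\phat
\]
is split surjective. Its kernel on $\pi_{2p-2}$ is infinite.
\end{cor}

The extra classes are visible at height one. Levy~\cite{Levy} discovered
that the $K$-groups of the $K(1)$-local sphere contain infinite families
of $p$-torsion classes. We show that one such family lifts through the
whole chromatic tower. Theorem~\ref{main} is an immediate consequence.

\begin{thm}\label{main:classes}
There are classes $x_1,x_2,\dotsc$ in $\pi_{2p-2}\holim_nK(L_n\bS)$,
killed by $p$, whose images in the cokernel of
\[
\pi_{2p-2}K(\bS\phat)\longrightarrow\pi_{2p-2}K(L_{K(1)}\bS)
\]
are linearly independent over $\bF_p$. They remain independent when $K$
is replaced by its $p$-completion.
\end{thm}

The classes lift for the following reason. For an automorphism $g$ of a
formal group of height $m$, the number $\frac1m\log\det g$ is constant in
connected families, even when the height jumps. The inertia stack of the
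moduli of formal groups of finite height therefore has many idempotents.
We realize these in a variant $F$ of $TR$ that maps to $K$-theory
(Section~\ref{sec:F}). At a single height they come from the cochains on
the circle, whose $THH$ was analyzed by
Burklund-Hahn-Levy-Schlank~\cite[\S3]{BHLS} (Section~\ref{sec:circle}).
We compare different heights using a resolution argument of
Levy-Sosnilo~\cite{LS}, together with a norm construction that deals with
torsion in the Morava stabilizer groups (Sections~\ref{sec:tame}
and~\ref{sec:overlap}). We glue the idempotents in Section~\ref{sec:glue}
and detect the resulting classes in Section~\ref{sec:detect}.

We do not settle the $L_n^f$ form of the conjecture. Our argument uses the
faithfulness of Morava $E$-theory in the $K(m)$-local category, and the
telescopic analogue of this fails for $m\geq2$.

\subsection*{Conventions}
Spectra are $p$-local, $\bS=\bS_{(p)}$, and $\bT$ is the circle group. We
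use nonconnective $K$-theory, which makes no difference to the statements
above. A \emph{category} is a small idempotent complete stable
$\bS$-linear $\infty$-category, and an \emph{exact sequence} is a Verdier
sequence up to idempotent completion. Localizing invariants need not
preserve filtered colimits.

A \emph{tensor category} is a symmetric monoidal category in which all
objects are dualizable. We write $\Gamma(X)=\map(\one,X)$ for the spectrum
of sections. Tensor products over a tensor category preserve exact
sequences of modules. For a finite spectrum $M$, the \emph{completion}
$\cC^\wedge_M$ is the thick subcategory generated by the image of $\cC$ in
the Bousfield localization of $\Ind\cC$ at $M$. Its mapping spectra between
objects of $\cC$ are the $M$-completions of those of $\cC$, and
$\cC\to\cC^\wedge_M$ is an equivalence on the thick ideals generated by $M$.

An \emph{idempotent} of a commutative ring spectrum $R$ is an idempotent of
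$\pi_0R$. These form the discrete space of ring maps $\bS\times\bS\to R$, so
passage to idempotents takes homotopy limits of rings to limits of sets.

\section{$TR$ of a category and its connective approximation}
\label{sec:F}

In this section, we construct the invariant $F$ and its map to $K$-theory.
Trace methods produce $K$-theory classes only under connectivity
hypotheses, so we keep just the part of $TR$ that comes from connective
categories.

\begin{defn}
A category is \emph{connective} if it is generated as a thick subcategory
by objects among which all mapping spectra are connective. The \emph{tame}
categories form the smallest class that contains the connective categories
and has the two-out-of-three property for exact sequences.
\end{defn}

For example, $\Perf(\Sc)$ is tame: it is the kernel of the localization of
$\Perf(\bS[t^{\pm1}])$ that inverts $t-1$.

Let $\mathcal U$ be the universal localizing invariant, constructed as
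in~\cite{BGT} but in a larger universe and without the condition on
filtered colimits. Its target $\Mot$ is a symmetric monoidal localization
of the presheaves of spectra on categories. Every localizing invariant $E$
extends to a colimit preserving functor on $\Mot$, which is lax symmetric
monoidal if $E$ is. The localizing subcategory of $\Mot$ generated by the
connective categories contains the unit and is closed under tensor
products. The colocalization $\rho$ onto it is therefore exact and lax
symmetric monoidal. Put $E^c=E\circ\rho\circ\mathcal U$. The following is
immediate from the construction.

\begin{prop}\label{prop:approx}
The functor $E^c$ is a localizing invariant, and the natural map $E^c\to E$
is an equivalence on tame categories. Both the functor and the map are lax
symmetric monoidal if $E$ is. If $E\to E'$ is a mod $p$ equivalence on
connective categories, then $E^c\to(E')^c$ is a mod $p$ equivalence on all
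categories.
\end{prop}

We use cyclotomic spectra in the sense of Nikolaus-Scholze~\cite{NS}. Let
$V=\bigoplus_{r\geq0}\Sigma^\infty_+\bT/C_{p^r}$ be the cyclotomic summand
of $THH(\bS[t])$ consisting of the weights $p^r$. For a cyclotomic spectrum
$X$, we take as the definition of $TR(X)$ the cyclotomic mapping spectrum
\begin{equation}\label{eq:TR}
\map(V,X)=\hoeq\Bigl(\varphi,\can\colon\prod_{r\geq0}X^{hC_{p^r}}
\rightrightarrows\prod_{r\geq0}(X^{tC_p})^{hC_{p^r}}\Bigr)
\end{equation}
(compare~\cite{BM,McC}). Then $TR(\cC)=TR(THH(\cC))$ is a lax symmetric
monoidal localizing invariant.

\begin{defn}
Let $F(\cC)=TR^c(\cC)\phat$.
\end{defn}

Since $F(\bQ)=TR(\bQ)\phat=0$, the functor $F$ vanishes on rational
categories. It follows that $F(\cC)\simeq F(\cC^\wedge_{\bS/p})$.

Let $K^\rel(\cC)$ be the fiber of $K(\cC)\to K(\cC\otimes\bZ_{(p)})$, and
define $TC^\rel$ likewise. Then $TC^\rel(\cC)=TC(THH(\cC)\otimes Y)$, where
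$Y$ is the fiber of $\bS\to THH(\bZ_{(p)})$. Let $\alpha$ be a generator of
$\pi_{2p-3}\bS=\bZ/p$. It lifts uniquely to the fiber of
$\bS\to\bZ_{(p)}$, and so gives a class $\alpha\in\pi_{2p-3}Y$. For a
$\bT$-spectrum $X$, we write $d$ for the Connes operator
$\Sigma X\to\Sigma X_{h\bT}\to X^{h\bT}\to X$.

\begin{prop}\label{prop:beta}
There is a natural map $\beta\colon\Sigma^{2p-2}F\to K^\rel$ that factors
through $\Sigma^{2p-2}F/p$ and has the following property. For
$e\in\pi_0F(\cC)$, let $\bar e\colon V\to THH(\cC)\phat$ be the associated
$\bT$-equivariant map. Then the $p$-completed Dennis trace of $\beta(e)$ is
$(\bar e\otimes1)(\bar\kappa)$, where
$\bar\kappa\in\pi_{2p-2}(V\otimes Y)\phat$ is a fixed class whose component
in weight one is $d(t\otimes\alpha)$.
\end{prop}

\begin{proof}
Let $\bS[y]$ be the free associative ring spectrum on a class of degree
$a=2p-3$. The weight $m$ summand of $THH(\bS[y])$ is
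$\bT_+\wedge_{C_m}S^{ma}$ for $m\geq1$. The Frobenius vanishes on the graded
pieces of the weight filtration, so $p$-adically the reduced $TC$ has a
complete filtration with graded pieces $\Sigma(S^{ma})_{hC_m}$. Hence
$\pi_{2p-2}$ of reduced $TC(\bS[y])\phat$ contains a class whose image in
the weight one summand of $THH$ is $dy$.

Sending $y$ to $\alpha t$ gives a map of pairs of graded rings
$(\bS[y],\bS)\to(\bS[t],\bZ_{(p)}[t])$. It carries this class to
$\pi_{2p-2}TC^\rel(\bS[t])\phat$. The latter group is $\bF_p[t]$, by the
Dundas-Goodwillie-McCarthy theorem and Waldhausen's formula for the lowest
relative $K$-group (see~\cite[\S3]{Levy}). The class therefore extends over
the Moore spectrum. Projecting to $V$, we get a map
$\kappa\colon\Sigma^{2p-2}\bS/p\to TC(V\otimes Y)$, and we let $\bar\kappa$
be the underlying class of its bottom cell.

Composition with $\kappa$ defines a natural map
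$\Sigma^{2p-2}TR/p\to TC^\rel$, and hence a map
$\Sigma^{2p-2}F/p\to(TC^\rel)^c$. The trace $K^\rel\to TC^\rel$ is a mod $p$
equivalence on connective categories, by the Dundas-Goodwillie-McCarthy
theorem in the form given in~\cite{ES}. By Proposition~\ref{prop:approx},
our map lifts uniquely to $(K^\rel)^c$, which maps to $K^\rel$. The formula
for the trace holds by construction.
\end{proof}

\section{Cochains on the circle and idempotents in $F$}
\label{sec:circle}

In this section, we attach idempotents of $F(\cC)$ to a map from the
cochains on the circle. The underlying facts are that $THH(\Sc)\phat$
decomposes over $\bZ_p$ and that its Frobenius multiplies the parameter by
$p$. They are due to~\cite[\S3]{BHLS}; we derive them in the form we need.

For a commutative ring spectrum $R$, let $Z(R)$ be the space of commutative
ring maps $\Sc\to R\phat$. This functor preserves limits, and the group
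structure of $S^1$ makes it a connective $\bZ$-module. Let $\Lambda(R)$ be
the group of continuous functions $\Spec\pi_0(R\phat)\to\bZ_p$. For a tensor
category $\cC$, we write $Z(\cC)$ and $\Lambda(\cC)$ for the values on
$\Gamma(\one)$.

\begin{prop}
The space $\Omega Z(R)$ is naturally the discrete group $\Lambda(R)$. The
loop that rotates the circle $a$ times corresponds to the constant function
$a$.
\end{prop}

\begin{proof}
On $p$-complete rings, $\Omega Z$ is corepresented by
$\bS\otimes_{\Sc}\bS$. This ring is connective, and its mod $p$ homology is
the ring $C(\bZ_p,\bF_p)$ of continuous functions, concentrated in degree
zero. Rotation $a$ times gives evaluation at $a$. Lifting idempotents
identifies its $p$-completion with that of $\colim_k\bS^{\bZ/p^k}$. The group
structures agree because $\bZ$ is dense in $\bZ_p$.
\end{proof}

A \emph{loop} on a tensor category $\cC$ is a tensor functor
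$f\colon\cC\to\cD$ together with a monoidal automorphism $\gamma$ of $f$. It
carries $\zeta\in Z(\cC)$ to a loop in $Z(\cD)$, and so to a function
$\langle\gamma,\zeta\rangle\in\Lambda(\cD)$, additive in each variable. The
universal loop has target $\cC\otimes_{\cC\otimes\cC}\cC$. The endomorphism
ring of the unit there is the coend of the spectra
$\Gamma(X^\vee\otimes X)$, which is $THH(\cC)$ (see~\cite[\S3.8]{GKRV}). We
denote the resulting function by
\[
w_\zeta\in\Lambda(THH(\cC)).
\]
Equivalently, $w_\zeta$ is the $\bT$-orbit of $\zeta$ in $Z(THH(\cC))$. Thus
$w_\zeta=0$ if and only if $\langle\gamma,\zeta\rangle=0$ for all loops.

For a prime $q$, let
\[
P_q(R)=(R^{\otimes q})^{hC_q}\times_{(R^{\otimes q})^{tC_q}}R,
\]
where the map from $R$ is the Tate diagonal. The addition
$(S^1)^q\to S^1$ is $C_q$-invariant, so each $\zeta\in Z(R)$ determines an
element $\sum\zeta_i$ of $Z((R^{\otimes q})^{hC_q})$.

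\begin{prop}\label{prop:nu}
For $\zeta\in Z(R)$, there is an element $\nu\zeta\in Z(P_q(R))$ with
components $\sum\zeta_i$ and $q\zeta$.
\end{prop}

\begin{proof}
Since $P_q$ preserves mod $p$ equivalences, it suffices to treat $R=\Sc$ and
$\zeta=\id$. The torus $(S^1)^q$ is obtained from its diagonal by attaching
finitely many free $C_q$-cells. The multiplication
$(R^{\otimes q})^{tC_q}\to R^{tC_q}$ is therefore an equivalence. It takes
$\sum\zeta_i$ to the image of $q\zeta$ under the canonical map
$R\to R^{tC_q}$. It takes the Tate diagonal to the Tate-valued Frobenius of
$R$. This Frobenius is the canonical map by naturality, because $R$ is a
finite limit of copies of $\bS$.
\end{proof}

\begin{prop}\label{prop:frob}
Let $X=THH(\Sc)$ and $w=w_{\id}\in\Lambda(X)=\Lambda(X^{hC_p})$. Then
$p\,\varphi(w)=\can(w)$ in $\Lambda(X^{tC_p})$.
\end{prop}

\begin{proof}
Write $\zeta=\id$, and let $\sigma\in Z(X^{hC_p})$ be the image of
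$\sum\zeta_i$ under the map induced by $C_p\subset\bT$. The restriction of
$\varphi$ to $\Sc$ factors through the Tate diagonal \cite[IV.2.3]{NS}, so
Proposition~\ref{prop:nu} gives $\varphi(p\zeta)=\can(\sigma)$. Taking orbits
gives $p\,\varphi(w)=\can(w')$, where $w'$ is the $\bT/C_p$-orbit of
$\sigma$. The $\bT$-orbit of $\sigma$ is $pw'$. It is also $pw$, because
$\sigma$ maps to $p\zeta$ in $Z(X)$. As $\Lambda(X)$ is torsion free, $w'=w$.
\end{proof}

By~\eqref{eq:TR}, an idempotent of $TR(\cC)\phat$ is the same as a sequence
$(e_r)_{r\geq0}$ of idempotents of $THH(\cC)\phat$ with
$\varphi(e_r)=\can(e_{r+1})$. Let $U\subset\bQ_p$ be compact and open, with
characteristic function $1_U$. By Proposition~\ref{prop:frob}, the sequence
$1_{p^rU}(w)$ is an idempotent of $TR(\Sc)\phat=F(\Sc)$.

\begin{defn}
For $\zeta\in Z(\cC)$, let $e(\zeta,U)$ be the image of this idempotent under
the map $F(\Sc)\to F(\cC^\wedge_{\bS/p})\simeq F(\cC)$ induced by $\zeta$.
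\end{defn}

These idempotents are natural in tensor functors.

\begin{prop}\label{prop:compare}
Let $a,b$ be positive integers. If $\cC$ is tame and
$a\,w_\zeta=b\,w_{\zeta'}$, then $e(\zeta,bU)=e(\zeta',aU)$. For arbitrary
$\cC$, we have $e(a\zeta,aU)=e(\zeta,U)$.
\end{prop}

\begin{proof}
For tame $\cC$ we have $F(\cC)=TR(\cC)\phat$, and the sequences
$1_{p^rbU}(w_\zeta)$ and $1_{p^raU}(w_{\zeta'})$ coincide. The second
statement follows from the first in the universal case $\cC=\Perf(\Sc)$.
\end{proof}

\section{The Levy-Sosnilo resolution and tame tensor categories}
\label{sec:tame}

In this section, we build the tame categories to which we will apply
Proposition~\ref{prop:compare}. We begin with a variant of the resolution
theorem of Levy and Sosnilo~\cite{LS}, whose method goes back to
\cite[\S3]{Levy}. We include a proof.

\begin{prop}\label{prop:LS}
Let $\cC$ be generated as a thick subcategory by a class $\cP$ that contains
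$0$ and is closed under extensions. Suppose that for some $c\geq0$ and all
$X,X'\in\cP$:
\begin{enumerate}
\item[(a)] $\map(X,X')$ is $(-c)$-connective, and
\item[(b)] each map $\Sigma^{-j}X\to X'$ with $j\geq1$ is killed by some map
$X'\to X''$ with cofiber in $\cP$.
\end{enumerate}
Then $\cC$ is tame.
\end{prop}

\begin{proof}
We use induction on $c$, the case $c=0$ being clear. Let
$\cQ\subset\Ind\cC$ consist of the colimits of continuous well-ordered
sequences $(Q_i)$ with $Q_0=0$ and $Q_{i+1}/Q_i\in\cP$, of length less than a
fixed sufficiently large regular cardinal. This class is closed under
extensions. Let $\cQ_m$ consist of those $Q\in\cQ$ for which $\map(X,Q)$ is
$(-m)$-connective for all $X\in\cP$. By (a) and compactness, $\cQ=\cQ_c$. We
make three observations.

(1) If $Q\in\cQ$ and $Q'\in\cQ_m$, then $\map(Q,Q')$ is $(-m)$-connective.
Indeed, for $j>m$ a nullhomotopy of a map $Q\to\Sigma^jQ'$ can be
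constructed one cell at a time.

(2) Every map from an object $C\in\cC$ to $Q\in\cQ$ factors through some
$X\to Q$ with $X\in\cP$ and $Q/X\in\cQ$. We argue by induction on the length,
using compactness at limit ordinals. If $Q=Q_{i+1}$, let $P=Q/Q_i$ and let
$C'$ be the fiber of $C\to P$. Factor $C'\to Q_i$ through some $X'$ as
required. The cofiber $X$ of $\Sigma^{-1}P\to C'\to X'$ then lies in $\cP$,
receives a map from $C$ over $Q$, and has $Q/X=Q_i/X'$.

(3) Every $Q\in\cQ$ maps to some $I\in\cQ_0$ with $I/Q\in\cQ$. Indeed, by (2)
and (b), any map $\Sigma^{-j}X\to Q$ with $X\in\cP$ and $j\geq1$ is killed by
attaching one cell. We kill all such maps and repeat countably many times.
If $Q\in\cQ_m$ with $m\geq1$, then $I/Q\in\cQ_{m-1}$.

Let $\cD\supset\cC$ be the thick subcategory generated by $\cQ$. By (3) it is
generated by $\cQ_0$, so by (1) it is connective. It remains to show that
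$\cD/\cC$ is tame. The essential image $\cP'$ of $\cQ_{c-1}$ generates this
quotient. For $Q,Q'\in\cQ_{c-1}$, (2) shows that each map $\Sigma^{-j}Q\to Q'$
in $\cD/\cC$ is represented by a map $\Sigma^{-j}Q\to Q'/X$ in $\cD$ with
$X\in\cP$ and $Q'/X\in\cQ$. By (a), $Q'/X\in\cQ_{c-1}$. The case $j=1$ shows
that $\cP'$ is closed under extensions. By (1), $\cP'$ satisfies (a) with
$c-1$ in place of $c$, and by (3) it satisfies (b).
\end{proof}

\begin{defn}
A \emph{presentation} of a tensor category $\cS$ consists of a generating
class $\cP$ and a filtered diagram of commutative algebras $A_j$ such that:
\begin{enumerate}
\item $\cP$ contains $0$, $\one$, and the $A_j/\one$, and is closed under
extensions, tensor products, and duals;
\item for some $c$, $\Gamma(X)$ is $(-c)$-connective for all $X\in\cP$;
\item $\colim_j\Gamma(A_j\otimes X)$ is connective for all $X\in\cP$.
\end{enumerate}
\end{defn}

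A tensor category with a presentation is tame by Proposition~\ref{prop:LS},
using the maps $X'\to A_j\otimes X'$ in (b). Moreover, the $(c+1)$st tensor
power of $\Sigma^{-1}(A_j/\one)\to\one$ is null by (2). Tensoring with $A_j$
therefore detects zero objects, and continues to do so after applying any
tensor functor.

Presentations pass to tensor products, since
$\Gamma(X\boxtimes X')=\Gamma(X)\otimes\Gamma(X')$. They also behave well for
the \emph{reduced power} $\cS^\infty$, the quotient of $\cS^{\bN}$ by the
finitely supported sequences. Here
\[
\Gamma((X_i))=\colim_k\prod_{i\geq k}\Gamma(X_i).
\]
Let $\cS^b\subset\cS^\infty$ be the thick subcategory generated by the
sequences of objects of $\cP$. The formula shows that these sequences and the
algebras $(A_{j(i)})_i$ give a presentation of $\cS^b$. In each case we close
the generating class under extensions.

\begin{prop}\label{prop:cover}
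Let $\cS_0$ have a presentation. Every tensor functor $\cS_0\to\cO$ factors
through a tame tensor category $\cS$ such that
$\pi_0\Gamma_{\cS}(X)\to\pi_0\Gamma_{\cO}(X)$ is an isomorphism for all
$X\in\cP$.
\end{prop}

\begin{proof}
Let $R\in\Ind\cS_0$ be the image of the unit under the right adjoint. It is a
commutative algebra with $\Gamma(X\otimes R)=\Gamma_{\cO}(X)$. Give
$\Ind\cS_0$ the $t$-structure whose connective part is generated by $\cP$.
This part is closed under tensor products, so $\tau_{\geq0}R$ is a
commutative algebra. Let $\cS$ be its category of compact modules. Conditions
(2) and (3) extend from $\cP$ to all connective objects, so $\cS$ inherits a
presentation. Finally, the cofiber of $\Gamma_{\cS}(X)\to\Gamma_{\cO}(X)$ is
$\map(X^\vee,\tau_{\leq-1}R)$, which has homotopy only in negative degrees.
\end{proof}

The last construction of this section lets us descend along finite Galois
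extensions. It is a categorical form of the multiplicative norm, modeled on
Serre's use of coinduction for groups of finite virtual cohomological
dimension.

\begin{prop}\label{prop:norm}
Let $\cS$ be a tame tensor category and $q$ a prime. There is a tame tensor
category $\cS'$ with a tensor functor to $(\cS^{\otimes q})^{hC_q}$ and with
$\Gamma_{\cS'}(\one)=P_q(\Gamma_{\cS}(\one))$. If $a\,w_\zeta=b\,w_{\zeta'}$
for $\zeta,\zeta'\in Z(\cS)$, then $a\,w_{\nu\zeta}=b\,w_{\nu\zeta'}$.
\end{prop}

\begin{proof}
We first show that $(\cC^{\otimes q})_{hC_q}$ is tame for every tame $\cC$.
Tame categories are closed under tensor products, by induction in each
variable. If $\cC$ is connective, so is $(\cC^{\otimes q})_{hC_q}$. Given an
exact sequence $\cA\to\cB\to\cC$ of tame categories, filter $\cB^{\otimes q}$
by the number of factors lying in $\cA$. This filters
$(\cB^{\otimes q})_{hC_q}$ with layers $(\cA^{\otimes q})_{hC_q}$,
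$(\cC^{\otimes q})_{hC_q}$, and finite sums of the tame categories
$\cA^{\otimes i}\otimes\cC^{\otimes(q-i)}$. The claim for two of
$\cA,\cB,\cC$ thus implies it for the third.

Let $\cT=(\cS^{\otimes q})^{hC_q}$, and let
$\cJ\simeq(\cS^{\otimes q})_{hC_q}$ be the thick ideal generated by the
induced objects. The functor $X\mapsto X^{\otimes q}$ from $\cS$ to $\cT/\cJ$
is symmetric monoidal. It is exact because its cross terms are induced, and
it gives the Tate diagonal on endomorphisms of the unit (compare
\cite[III.1, III.3]{NS}). Put
\[
\cS'=\cT\times_{\cT/\cJ}\cS.
\]
The exact sequence $\cJ\to\cS'\to\cS$ shows that $\cS'$ is tame. The algebra
$A=\one^{C_q}$ generates the ideal $\cJ$, and its category of modules in
$\cS'$ is $\cS^{\otimes q}$.

Let $\xi=a\,\nu\zeta-b\,\nu\zeta'$. The images of $\xi$ in $Z(\cS)$ and
$Z(\cS^{\otimes q})$ have $w=0$. We must show that
$\langle\gamma,\xi\rangle=0$ for each loop $(f,\gamma)$ on $\cS'$, with target
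$\cD$ say. An idempotent $e$ of $\Gamma_{\cD}(\one)\phat$ vanishes if and only
if the summand $e(\one/p)$ of $\one/p$ does. An object that lies in the ideal
generated by $fA$ and is annihilated by $fA$ has zero tensor square, and so is
zero. It therefore suffices to prove the vanishing in the quotient of $\cD$ by
$fA$ and in the category of $fA$-modules.

In the quotient, the loop factors through $\cS$, so
$\langle\gamma,\xi\rangle=0$. In the category of modules,
$fA\cong\one^{\times q}$. The extensions of $f$ to $\cS^{\otimes q}$ are the
algebra maps $fA\to\one$. They form a nonempty discrete space on which
$\gamma^{q!}$ acts trivially. Thus $\gamma^{q!}$ extends to a loop on
$\cS^{\otimes q}$, and $q!\langle\gamma,\xi\rangle=0$. Since $\Lambda$ is
torsion free, this completes the proof.
\end{proof}

\section{Dieudonn\'e theory and the overlap of two heights}
\label{sec:overlap}

In this section, we define idempotents at each height and show that they agree
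where two heights meet.

Let $\cC_m=\Perf(L_m\bS)$. For $m\geq1$, let $M_m$ be a finite spectrum of
type $m$ and let $\cK_m$ be the category of dualizable $K(m)$-local spectra.
Let $E_m$ be Morava $E$-theory, with stabilizer group
$\bG_m=\cO_{D_m}^\times\rtimes\mathrm{Gal}(\bF_{p^m}/\bF_p)$. We use the
following facts from \cite{DH}, \cite[5.4.4]{Rog}, and \cite[\S10]{Mat}. For
open subgroups $H$, the rings $E_m^{hH}$ lie in $\cK_m$, and normal inclusions
give descendable Galois extensions. Their $K(m)$-local colimit is $E_m$, which
is faithful over each of them. The $K(m)$-local Amitsur complex of
$E_m^{hH}\to E_m$ has terms $C(H^\bullet,E_m)$ and totalization $E_m^{hH}$.

Define $\lambda_m\colon\bG_m\to\bZ_p$ to be zero on the Galois group and
\[
\lambda_m(g)=\log(\Nrd g)/\log(1+p)\qquad\text{for }g\in\cO_{D_m}^\times.
\]
We have $\Lambda(C(\bG_m^\bullet,E_m))=C(\bG_m^\bullet,\bZ_p)$, and $Z$
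preserves limits. The cocycle $\lambda_m$ therefore defines by descent an
element $\zeta_m\in Z(L_{K(m)}\bS)$. For $1\leq h<n$, put
\[
\hK_m=(\cK_m^\infty)^\wedge_{M_m},\qquad
\cO_{h,n}=(\hK_h\otimes_{\cC_n}\hK_n)^\wedge_{M_h}.
\]
The mapping spectra of $\hK_m$ are $K(m)$-local, and those of $\cO_{h,n}$ are
$K(h)$-local. The category $\hK_m$ is an elementary substitute for the nuclear
modules of Clausen-Scholze and Efimov (see~\cite{Ef}). Its advantage over
$\cK_m$ is that $E_m$ maps to the sections of a dualizable algebra in it. The
goal of this section is the following theorem.

\begin{thm}\label{thm:overlap}
For $1\leq h<n$ and $U\subset\bQ_p$ compact open,
$e(\zeta_h,hU)=e(\zeta_n,nU)$ in $F(\cO_{h,n})$.
\end{thm}

Let $N_m=1+p^2\cO_{D_m}$ and $N=N_h\times N_n$. Define $\mu\colon N\to\bZ_p$ by
\[
\mu(g_h,g_n)=n\lambda_h(g_h)-h\lambda_n(g_n).
\]
The arithmetic input is that $\mu$ vanishes on elements with a fixed point.

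\begin{prop}\label{prop:fixed}
Let $T$ be a $K(h)$-local commutative ring spectrum with ring maps from
$C(N_h,E_h)$ and $C(N_n,E_n)$. Let $\eta_L,\eta_R\colon E_h\otimes E_n\to T$ be
the maps given by the left and right units, and let $J\subset\pi_0T$ be the
ideal generated by the elements $\eta_L(u)-\eta_R(u)$ of degree zero. If
$\epsilon\colon N\to\{0,1\}$ is locally constant and vanishes on the kernel of
$\mu$, then $\epsilon\in J$.
\end{prop}

\begin{proof}
Otherwise some maximal ideal of $\pi_0T$ contains $J$ and $1-\epsilon$. Let
$\Omega$ be its residue field. Since $T$ is $K(h)$-local, the maximal ideal of
$\pi_0E_h$ maps into the Jacobson radical of $\pi_0T$. The map
$C(N_h,\pi_0E_h)\to\Omega$ therefore factors through $\bF_{p^h}$ by evaluation
at a point $g_h\in N_h$.

Let $R=C(N_n,\pi_0E_n)/(p,\eta_L-\eta_R)$, and let $x\in\Spec R$ be the point
given by $\Omega$. The finite flat group schemes
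$\Spec\pi_0E_n[[z]]/[p^k](z)$ form a $p$-divisible group $\cG$ of height $n$.
The tautological isomorphism between its two pullbacks to $C(N_n,\pi_0E_n)$
becomes an automorphism $\delta$ of $\cG$ over $R$. The identity component of
$\cG$ over $\Omega$ is the formal group of $E_n$. Over $\pi_0(E_h\otimes E_n)$
this formal group is canonically isomorphic to that of $E_h$. The two pullbacks
of this isomorphism to $\Omega$ agree, since $J$ maps to zero. It follows that
$\delta$ acts on the identity component as $g_h$.

The characteristic polynomial of $\delta$ on the Dieudonn\'e modules of the
geometric fibers is invariant under specialization in $\Spec R$. Indeed, the
Dieudonn\'e crystal~\cite{BBM} gives a finite projective module over
$W(R_{\mathrm{perf}})$, compatibly with base change. Its Frobenius is an isogeny
commuting with $\delta$. The coefficients of the characteristic polynomial are
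therefore fixed by Frobenius, and so are continuous functions
$\Spec R\to\bZ_p$.

Specialize $x$ to a closed point. By completeness, this point lies over the
closed point of $\Spec\pi_0E_n$, and so is given by some $g_n\in N_n$. The
characteristic polynomial there is the reduced characteristic polynomial of
$g_n$. Because $D_n$ is a division algebra, it is a power of an irreducible
polynomial over $\bQ_p$. The reduced characteristic polynomial of $g_h$ divides
it, and so is a power of the same irreducible polynomial. Comparing constant
terms gives $\Nrd(g_h)^n=\Nrd(g_n)^h$, so $\mu(g_h,g_n)=0$. But specialization
does not change the values of idempotents, so $\epsilon(g_h,g_n)=1$. This is a
contradiction.
\end{proof}

For open subgroups $H_m\supset N_m$ of $\bG_m$, write $H=H_h\times H_n$ and let
$\cO_H$ be the category of modules over $E_h^{hH_h}\otimes E_n^{hH_n}$ in
$\cO_{h,n}$. A \emph{model} for $H$ is a tame tensor category $\cS$ with a tensor
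functor to $\cO_H$ and elements $\zeta,\zeta'\in Z(\cS)$ such that
\begin{enumerate}
\item $\zeta\mapsto a\zeta_h$ and $\zeta'\mapsto a\zeta_n$ for some integer
$a\geq1$, and
\item $n\,w_\zeta=h\,w_{\zeta'}$.
\end{enumerate}

\begin{prop}\label{prop:model}
There is a model for $N$.
\end{prop}

\begin{proof}
The group $N_m$ is uniform of dimension $m^2$, so its cohomology with discrete
$p$-local coefficients vanishes above degree $m^2+1$. Let
$N_{m,j}=1+p^{j+2}\cO_{D_m}$. Hypercomplete sheaves of spectra on finite
$N_m$-sets are Postnikov complete, and are compactly generated by the self-dual
algebras $A_{m,j}=\one^{N_m/N_{m,j}}$ (see~\cite[\S\S2, 4.1]{CM}). Let $\cH_m$ be
the tensor category of compact objects. The functor
$\colim_j\Gamma(A_{m,j}\otimes-)$ is the stalk. Hence the $A_{m,j}$, together
with the objects whose stalk is a finite sum of copies of $\bS$, give a
presentation of $\cH_m$. Descent along $\colim_jA_{m,j}$ turns the cocycle
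$\lambda_m$ into an element of $Z(\cH_m)$.

Galois descent gives a symmetric monoidal left adjoint from sheaves on finite
$N_m$-sets to $K(m)$-local $E_m^{hN_m}$-modules, taking $A_{m,j}$ to
$E_m^{hN_{m,j}}$. A sheaf with zero stalk is annihilated by $\colim_jA_{m,j}$.
Its image is annihilated by $E_m$, and so is zero. The functor therefore factors
through the hypercompletion. Taking reduced powers, we obtain a tensor functor
\[
\cS_0=\cH_h^b\otimes\cH_n^b\longrightarrow\cO_N.
\]
Factor it through a tame category $\cS$ as in Proposition~\ref{prop:cover}. The
two cocycles give $\zeta,\zeta'\in Z(\cS)$ mapping to $\zeta_h,\zeta_n$. It
remains to show that $\xi=n\zeta-h\zeta'$ has $w_\xi=0$.

Let $A_m\in\cH_m^b$ be the sequence $(A_{m,i})_i$, and let $A=A_h\otimes A_n$.
The constant sequences $A_{m,j}$ map compatibly to $A_m$. In $\hK_m$, the
sections of $A_m$ thus receive a ring map from $\colim_jE_m^{hN_{m,j}}$. Being
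$K(m)$-local, they receive a ring map from $E_m$. In the same way, the sections
of the image of $A_m\otimes A_m$ receive a map from $C(N_m,E_m)$, compatibly with
the two units. So Proposition~\ref{prop:fixed} applies to
$T=\Gamma_{\cO_N}(A\otimes A)$. Fix $k$, and let $\epsilon$ be the characteristic
function of the set where $\mu\notin p^k\bZ_p$. Using the isomorphisms of
Proposition~\ref{prop:cover}, we get a relation
\begin{equation}\label{eq:relation}
\epsilon=\sum_i b_i\,(u_i\otimes1-1\otimes u_i)
\quad\text{in }\pi_0\Gamma_{\cS}(A\otimes A),
\qquad u_i\in\pi_0\Gamma_{\cS}(A).
\end{equation}

Now let $(f,\gamma)$ be a loop on $\cS$. The algebra map
$(\id,\gamma_A)\colon fA\otimes fA\to fA$ induces a ring map
$\theta\colon\Gamma_{\cS}(A\otimes A)\to\Gamma(fA)$. Naturality of $\gamma$ for
the morphism $u_i\colon\one\to A$ says that
$\theta(u_i\otimes1)=\theta(1\otimes u_i)$. By~\eqref{eq:relation},
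$\theta(\epsilon)=0$. Since $k$ was arbitrary, $\theta(\mu)=0$ in
$\Lambda(\Gamma(fA))$.

By its construction, $\xi$ has a trivialization $\tau$ over $\Gamma(A)$ whose two
images over $\Gamma(A\otimes A)$ differ by $\mu$. Transporting $\tau$ around the
loop shows that the image of $\langle\gamma,\xi\rangle$ in $\Lambda(\Gamma(fA))$
is, up to sign, the difference between $f(\tau)$ and $\gamma_Af(\tau)$. This
difference is $\theta(\mu)=0$. For each $k$, the summand of $\one/p$ on which
$\langle\gamma,\xi\rangle\notin p^k\bZ_p$ is therefore annihilated by $fA$. Since
$A$ belongs to the presentation of $\cS_0$, this summand is zero. Thus
$\langle\gamma,\xi\rangle=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:overlap}]
The finite groups $\bG_m/N_m$ are solvable. We can therefore pass from $N$ to
$\bG_h\times\bG_n$ through a chain of product subgroups, each normal of prime
index in the next. Let $H'\triangleleft H$ be a step of index $q$, and let $\cS$
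be a model for $H'$. Tensor product is the coproduct of tensor categories, so
$\cS\to\cO_{H'}$ extends to a $C_q$-equivariant tensor functor
$\cS^{\otimes q}\to\cO_{H'}$. With $\cS'$ as in Proposition~\ref{prop:norm},
Galois descent gives
\[
\cS'\longrightarrow(\cS^{\otimes q})^{hC_q}\longrightarrow
(\cO_{H'})^{hC_q}\simeq\cO_H.
\]
The image $a\zeta_h$ of $\zeta$ comes from $\cO_H$. The associated equivariant
map out of $(\Sc)^{\otimes q}$ thus factors through the multiplication, and so
$\nu\zeta$ maps to $qa\zeta_h$. Likewise $\nu\zeta'$ maps to $qa\zeta_n$. By
Proposition~\ref{prop:norm}, $\cS'$ is a model for $H$.

Starting from Proposition~\ref{prop:model}, we arrive at a model
$\cS\to\cO_{h,n}$ for $\bG_h\times\bG_n$. By Proposition~\ref{prop:compare},
$e(\zeta,ahU)=e(\zeta',anU)$ in $F(\cS)$, and these idempotents map to
$e(\zeta_h,hU)$ and $e(\zeta_n,nU)$.
\end{proof}

\section{Chromatic fracture and $F(L_n\bS)$}
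\label{sec:glue}

In this section, we assemble the idempotents of the previous section and prove
the following theorem.

\begin{thm}\label{thm:glue}
For each compact open $U\subset\bQ_p$, there is an idempotent $e(U)$ of
$\holim_nF(L_n\bS)$ whose image in $F(L_{K(1)}\bS)$ is $e(\zeta_1,U)$.
\end{thm}

We need a way to return from reduced powers. Let $s$ be the shift
$(X_i)\mapsto(X_{i+1})$. The next argument is related to the use of tail sums
in~\cite{Ko}.

\begin{prop}\label{prop:shift}
For a module $\cN$ over a tensor category $\cC$, the spectrum $F(\cN)$ is the
homotopy equalizer of $\id$ and $s$ on $F(\cN\otimes_{\cC}\cC^\infty)$.
\end{prop}

\begin{proof}
Let $\Delta\colon\cC\to\cC^{\bN}$ be the diagonal and $\pi$ the projection to the
zeroth factor. Define $\sigma$ on $\cC^{\bN}$ by
$(\sigma X)_i=\bigoplus_{j<i}X_j$. We have equivalences of $\cC$-linear functors
\[
\pi\Delta\simeq\id,\qquad s\sigma\simeq\sigma\oplus\id,\qquad
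\sigma s\oplus\Delta\pi\simeq\sigma\oplus\id.
\]
Hence $s-1$ is surjective on $\pi_*F(\cN\otimes_{\cC}\cC^{\bN})$, and its kernel
is $\pi_*F(\cN)$. This proves the statement with $\cC^{\bN}$ in place of
$\cC^\infty$. On the finitely supported sequences, the functor
$\bigoplus_{k\geq0}s^k$ induces an inverse to $1-s$. Passing to the quotient
therefore does not change the equalizer.
\end{proof}

Let $\cM_m\subset\cC_m$ be the thick ideal generated by $M_m$. By
\cite[6.10, 8.5]{HS}, the quotient $\cC_m/\cM_m$ is $\cC_{m-1}$, and $\cM_m$ is
also the ideal generated by $M_m$ in $\cK_m$. For any tensor category $\cB$ under
$\cC_m$, the ideal generated by $M_m$ is $\cM_m\otimes_{\cC_m}\cB$.

\begin{prop}\label{prop:ideal}
The functor $\cC_m^\infty\to\hK_m$ is an equivalence on the ideals generated by
$M_m$.
\end{prop}

\begin{proof}
Completion does not change the ideal, so we may replace $\hK_m$ by
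$\cK_m^\infty$. The functor is fully faithful on sequences in $\cM_m$. For a
sequence $X$ in $\cK_m$, the sequence $X'=M_m\otimes X$ lies in $\cM_m^{\bN}$ and
is a retract of $M_m\otimes M_m^\vee\otimes X'$. It therefore comes from the ideal
in $\cC_m^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
We construct idempotents $e_n$ of $F(\cC_n)$ such that $e_n$ maps to $e_{n-1}$ in
$F(\cC_{n-1})$ and to $e(\zeta_n,nU)$ in $F(\hK_n)$. We start from $F(\cC_0)=0$.
Given $e_{n-1}$, put $\cB=\cC_{n-1}\otimes_{\cC_n}\hK_n$. By
Proposition~\ref{prop:ideal},
\begin{equation}\label{eq:fracture}
F(\cC_n^\infty)\simeq
F(\cC_{n-1}\otimes_{\cC_n}\cC_n^\infty)\times_{F(\cB)}F(\hK_n).
\end{equation}

We claim that the idempotent $e=(e_{n-1}-e(\zeta_n,nU))^2$ of $F(\cB)$ is zero.
The $F(\cB)$-module $F(\cB)$ has a finite filtration with layers $F(\cB_h)$ for
$1\leq h<n$, where $\cB_h=\cM_h\otimes_{\cC_n}\hK_n$. By
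Proposition~\ref{prop:shift}, it suffices to show that $e$ annihilates each
$F(\cB_h\otimes_{\cC_h}\cC_h^\infty)$. By Proposition~\ref{prop:ideal}, the
category $\cB_h\otimes_{\cC_h}\cC_h^\infty$ is the ideal generated by $M_h$ in
$\cO_{h,n}$. So $e$ acts through its image in $F(\cO_{h,n})$. There $e_{n-1}$
becomes $e(\zeta_h,hU)$ by induction, and the image of $e$ vanishes by
Theorem~\ref{thm:overlap}. This proves the claim.

By~\eqref{eq:fracture}, $e_{n-1}$ and $e(\zeta_n,nU)$ now glue to a unique
idempotent of $F(\cC_n^\infty)$. Both are fixed by $s$, so the glued idempotent is
too. By Proposition~\ref{prop:shift}, it comes from a unique idempotent $e_n$ of
$F(\cC_n)$. The same proposition with $\cN=\cC_{n-1}$ shows that $e_n$ maps to
$e_{n-1}$.

The $e_n$ determine an idempotent of the homotopy limit. For $n=1$ we have
$F(\cC_1)\simeq F(L_{K(1)}\bS)$, and uniqueness gives $e_1=e(\zeta_1,U)$.
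\end{proof}

\section{Levy's localization sequence and $K(L_{K(1)}\bS)$}
\label{sec:detect}

In this section, we prove Theorem~\ref{main:classes}. Let $k$ be the connective
Adams summand $\ell\phat$ for $p$ odd, and $ko^\wedge_2$ for $p=2$. Let $\bZ$ act
by the Adams operation $\psi^{1+p}$, and put $j=k^{h\bZ}$ and
$j_0=\bZ_p^{h\bZ}=\bZ_p^{S^1}$. We use the following results.

\begin{thm}[Levy {\cite[Thm.~A]{Levy}}, Burklund-Levy \cite{BL}]\label{thm:levy}
There is a cofiber sequence $K(\bF_p)\to K(j)\to K(L_{K(1)}\bS)$, and the map
$K(\bZ_p)\to K(j_0)$ is a weak equivalence.
\end{thm}

The composite $\Sc=\bS^{h\bZ}\to j\to L_{K(1)}\bS$ becomes trivial in $Z(E_1)$. Its
descent cocycle is a continuous homomorphism $\bZ_p^\times\to\bZ_p$, which takes
$1+p$ to $1$ for a suitable orientation of the circle. This composite is therefore
$\zeta_1$. Write $K(j,j_0)$ for the fiber of $K(j)\to K(j_0)$, and let
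$z(U)\in\pi_{2p-2}K(j,j_0)$ be the image of $\beta(e(\id,U))$ under
$K^\rel(\Sc)\to K(j,j_0)$. Fix pairwise disjoint nonempty compact open subsets
$U_1,U_2,\dotsc$ of $\bZ_p^\times$.

\begin{prop}\label{prop:independent}
The classes $z(U_i)$ are linearly independent over $\bF_p$ in
$\pi_{2p-2}(K(j,j_0)\phat)$.
\end{prop}

\begin{proof}
We $p$-complete all spectra and abbreviate $1_U(w)$ to $1_U$. For
$U\subset\bZ_p^\times$ and $r\geq1$, we have $1_{\bZ_p^\times}1_{p^rU}=0$. So
multiplication by $1_{\bZ_p^\times}$ removes all weights but the first from the
formula of Proposition~\ref{prop:beta}. It takes the Dennis trace of
$\sum c_iz(U_i)$ to
\[
d(\phi\alpha)\in\pi_{2p-2}THH(j,j_0),\qquad\text{where }\phi=\sum c_i1_{U_i}.
\]
We show that this is nonzero when some $c_i$ is prime to $p$.

Let $m=2p-2$ for $p$ odd and $m=1$ for $p=2$. Filter the ring $j$ by the spectra
$(\tau_{\geq rm}k)^{h\bZ}$. The zeroth graded piece is $j_0$, and the first is
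$I=(\Sigma^m\pi_mk)^{h\bZ}$. The class $\alpha$ has nonzero image
$\bar\alpha\in\pi_{2p-3}I$: it is detected in $H^1(\bZ;\pi_{2p-2}k)$ for $p$ odd
and in $H^0(\bZ;\pi_1k)$ for $p=2$.

In the induced filtration of $THH(j)$, the first graded piece is the induced
$\bT$-spectrum $\bT_+\wedge THH(j_0;I)$. This gives an equivariant map
\[
THH(j,j_0)\longrightarrow\bT_+\wedge THH(j_0;I).
\]
It takes $\phi\alpha$ to the image of $\phi\bar\alpha$ under the inclusion of
$THH(j_0;I)$. The operator $d$ is split injective on this inclusion, so it
suffices to see that $\phi\bar\alpha$ is nonzero in
$THH(j_0;I)=THH(j_0)\otimes_{j_0}I$. Choose an integer $a\in U_i$. Rotating the
circle $a$ times defines a $j_0$-algebra map $THH(j_0)\to j_0$ that takes $w$ to
$a$. The induced map to $I$ takes $\phi\bar\alpha$ to $c_i\bar\alpha\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:classes}]
Let $x_i\in\pi_{2p-2}\holim_nK(L_n\bS)$ be the image of $\beta(e(U_i))$, with
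$e(U_i)$ as in Theorem~\ref{thm:glue}. It is killed by $p$ by
Proposition~\ref{prop:beta}. By naturality, $x_i$ and $z(U_i)$ have the same image
in $\pi_{2p-2}K(L_{K(1)}\bS)$.

Suppose that the image of $z\in\pi_{2p-2}K(j,j_0)$ in this group comes from
$\pi_{2p-2}K(\bS\phat)$. Since $K_{2p-2}(\bF_p)=0$, the first part of
Theorem~\ref{thm:levy} shows that the same is true of its image in
$\pi_{2p-2}K(j)$. The second part gives
\[
K(\bS\phat,\bZ_p)\simeq K(j,j_0)\times_{K(j)}K(\bS\phat).
\]
So $z$ comes from $\pi_{2p-2}K(\bS\phat,\bZ_p)$, which is $\bZ/p$ by Waldhausen's
formula.

By Proposition~\ref{prop:independent}, the linear relations among the images of
the $x_i$ in the cokernel therefore form a space of dimension at most one. The
same argument applies after $p$-completion, and an integral relation is also a
relation there. After we discard at most one of the $x_i$, no relation remains in
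either case.
\end{proof}

\end{document}
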